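# Disordered stealthy point processes via a majorization-based Levenberg–Marquardt method

Claude

*Autonomous unpublished manuscript*

**Abstract.** A point process is stealthy if its spectrum vanishes in a ball around the origin. Simulations suggest that stealthy processes can be disordered whenever $\chi<1/2$, the range in which there are fewer equations than coordinates. To our knowledge, no mixing example has been constructed for any $\chi>0$.

We construct mixing stealthy processes in $\mathbb R^3$ for every $\chi<1/2$, and in $\mathbb R^2$ for every $\chi<\pi/(4\sqrt3)\approx0.453$. For small $\chi$ we obtain mixing and isotropic examples in every dimension $d\ge2$. Our main tool is the fact that a Levenberg–Marquardt model majorizes the squared residual when its damping is proportional to the residual. This holds in arbitrary norms, so it applies to infinitely many points at once.

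## 1 Introduction

Let $\mathcal S$ be the space of real Schwartz functions on $\mathbb R^d$ whose Fourier transforms vanish outside the closed unit ball. We study the following problem:
$$\text{find a discrete set }X\subset\mathbb R^d\quad\text{such that}\quad\sum_{x\in X}f(x)=\rho\int f\quad\text{for all }f\in\mathcal S. \tag{1}$$
A solution is called *stealthy*, and so is a stationary point process that solves (1) almost surely. The density $\rho$ is customarily expressed through
$$\chi:=\frac{V_d}{2d\,(2\pi)^d\rho},$$
where $V_d$ is the volume of the unit ball [19]. Shrinking a solution gives solutions for all smaller values of $\chi$. Stealthy sets are ground states of band-limited pair potentials, and they model materials without single scattering at long wavelengths [3, 18, 19].

Suppose that $X$ consists of $n$ cosets $x_l+P$ of a lattice $P$ with reciprocal lattice $P^*$. By Poisson summation, $X$ is stealthy if
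$$\sum_{l=1}^ne^{-i\langle\zeta,x_l\rangle}=0\qquad\text{for all }\zeta\in P^*\text{ with }0<|\zeta|\le1. \tag{2}$$
For a large cell, (2) has about $2\chi\,dn$ real equations in $dn$ unknowns. Physicists solve it as a nonlinear least-squares problem. In two and three dimensions they observe disordered solutions up to the counting threshold $\chi=1/2$ [19, 20].

This raises two questions. Does any stealthy point process have a rigorous disorder property, such as mixing? If so, does this persist up to the threshold? See [10, 14] for the mathematical background.

### 1.1 Our contribution

Marumo, Okuno and Takeda [16] showed that the Levenberg–Marquardt (LM) model is an upper bound on the objective when the damping is at least a Lipschitz constant times the residual. We use this idea to turn approximately stealthy processes into exactly stealthy ones. The results are as follows.

1. **An LM method for point processes.** The majorization needs no inner product. We apply it in a Banach space of equivariant displacements, so the correction preserves mixing and symmetry. See Theorem 1 and Proposition 1.
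2. **Isotropic disorder in every dimension.** For every $d\ge2$ and all small $\chi$, there is a mixing, isotropic, stealthy point process. See Theorem 2.
3. **Regular solutions up to the threshold.** In $\mathbb R^3$, system (2) has solutions with $\chi$ arbitrarily close to $1/2$ whose linearization has full rank at every Bloch momentum. See Theorem 3.
4. **Disorder up to the threshold.** Mixing stealthy processes exist for every $\chi<1/2$ if $d=3$, and for every $\chi<\pi/(4\sqrt3)$ if $d=2$. See Theorem 4.

The first question is thus answered for all $d\ge2$, and the second for $d=3$. In the plane we fall short of $1/2$. The processes in item 4 are locally close to a crystal with a large cell, and we do not claim that they are isotropic. We also make no claim about the particular ensembles sampled in simulations.

### 1.2 Model of disorder

Let $\Pi=(\Pi_1,\Pi_2,\dots)$ be independent Poisson processes of unit intensity in $\mathbb R^d$. A *Poisson factor* is a measurable function of $\Pi$ that commutes with translations. It is *isotropic* if it commutes with all isometries. A Poisson factor inherits mixing of all orders from $\Pi$, so it has no Bragg peaks. All our processes are Poisson factors. They are also *hard-core*: the distances between their points have a positive deterministic lower bound.

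An *$r$-net* is a set whose points are more than $r$ apart and whose closed $r$-balls cover $\mathbb R^d$. To obtain one as an isotropic Poisson factor, run through $n=1,2,\dots$. Accept each point of $\Pi_n$ that is more than $r$ away from the rest of $\Pi_n$ and from all points accepted earlier. Almost surely, every rational ball contains an $r$-isolated point of some $\Pi_n$, which gives the covering property. Disjoint subsequences of $\Pi$ give independent nets.

### 1.3 Paper organization

Section 2 discusses earlier work, and Section 3 develops the LM method. Section 4 applies it to point processes and gives the isotropic examples. Section 5 constructs regular periodic solutions, and Section 6 makes them disordered. Section 7 lists open questions. Three proofs are deferred to Appendix A.

### 1.4 Notation

The Euclidean norm is $|\cdot|$. The reciprocal lattice of $P$ is $P^*=\{\zeta:\langle\zeta,P\rangle\subseteq2\pi\mathbb Z\}$. We write $\mathrm w(x):=(1+|x|)^{-d-1}$.

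We fix a real radial Schwartz function $\varphi$ whose Fourier transform equals $1$ on the unit ball. Then $\varphi*\nabla f=\nabla f$ for $f\in\mathcal S$. The letters $c$ and $C$ denote positive constants that do not depend on the small parameters $\varepsilon,\delta,s$.

## 2 Comparison with related works

Table 1 summarizes the constructions known to us.

**Table 1.** Constructions of stealthy and nearly stealthy processes.

| Construction | Exactly stealthy | Mixing | Range |
|---|---|---|---|
| Lattices and their unions [18] | yes | no | |
| Fourier quasicrystals [2, 13] | yes | no | |
| Stacked-slider phases [21] | yes | not established | |
| Moment matching in tilings [8] | to finite order | depends on the tiling | |
| Numerical minimization [19, 20] | numerically | not established | $\chi<1/2$ |
| **Theorem 2** (isotropic) | yes | yes | $d\ge2$, small $\chi$ |
| **Theorem 4** | yes | yes | $d=3$, $\chi<1/2$; $d=2$, $\chi<\pi/(4\sqrt3)$ |

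### 2.1 Stealthy processes

Ghosh and Lebowitz [10] proved that stealthy processes have bounded holes, and that the configuration outside a bounded set determines the one inside. Disorder therefore cannot be introduced by local resampling.

The restriction $d\ge2$ is necessary. In one dimension, a spectral gap bounds the variance of the number of points in intervals, and this rules out mixing [1].

### 2.2 Techniques

The existence statement in Theorem 1 is of Lyusternik–Graves type [11], and we do not claim it as new. The main work lies in constructing starting points that satisfy its hypothesis. The closest compact analogue of (1) is the existence of spherical designs. Those were obtained by degree theory in [4] and by verified solution of underdetermined equations in [5].

Several other ingredients are borrowed:

- matching moments cell by cell, from [8];
- rounding an equivariant flow to integers, as in [15];
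- stacking freely shifted lattice layers, from [21];
- bounding a rank through a tropical limit, as in [6];
- nested equivariant regions, familiar from ergodic theory and Borel combinatorics [9, 17].

## 3 Majorization lemma and LM method

Let $\mathcal U$ be a Banach space with closed unit ball $\mathcal B$, and let $\mathcal V$ be a normed space. Let $F:\mathcal U\to\mathcal V$ be differentiable, with a derivative $J$ that is $L$-Lipschitz on $\mathcal B$. At an iterate $u_k$, put $F_k:=F(u_k)$, $J_k:=J(u_k)$ and
$$m^k_\lambda(u):=\frac12\|F_k+J_k(u-u_k)\|^2+\frac\lambda2\|u-u_k\|^2 .$$

### 3.1 Majorization in arbitrary norms

The next lemma is the majorization lemma of [16], stated for general norms.

**Lemma 1.** *Let $u_k,u\in\mathcal B$ and $\lambda\ge L\|F_k\|>0$. If $m^k_\lambda(u)\le m^k_\lambda(u_k)$, then $\frac12\|F(u)\|^2\le m^k_\lambda(u)$.*

See Appendix A.1 for the proof.

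### 3.2 The method and its convergence

The model need not attain its infimum, so we accept approximate minimizers. The infimum is positive when $F_k\ne0$.

> **Algorithm 1.** Start from $u_0=0$. While $F_k\neq0$, set $\lambda=L\|F_k\|$ and choose $u_{k+1}\in\mathcal U$ with $m^k_\lambda(u_{k+1})\le4\inf m^k_\lambda$.

**Theorem 1.** *Let $0<\sigma\le L$. Suppose that for every $r\in\mathcal V$ there is $v\in\mathcal U$ with*
$$\|v\|\le\|r\|/\sigma,\qquad\|r+J(0)v\|\le\|r\|/4. \tag{3}$$
*If $\|F_0\|\le\sigma^2/(64L)$, then Algorithm 1 reaches or converges to a zero $u_*$ of $F$ with $\|u_*\|\le8\|F_0\|/\sigma$.*

*Proof.* We show by induction that
$$\|u_{k+1}-u_k\|\le4\|F_k\|/\sigma,\qquad\|F_{k+1}\|\le\|F_k\|/2. \tag{4}$$
If (4) holds for all earlier indices, then $\|u_k\|\le8\|F_0\|/\sigma\le\sigma/(8L)$. Hence the vector $v$ in (3) satisfies $\|r+J_kv\|\le\|r\|/2$.

Apply this repeatedly, starting from $r=F_k$, and sum the resulting vectors. We obtain $v$ with $J_kv=-F_k$ and $\|v\|\le2\|F_k\|/\sigma$. Therefore
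$$m^k_\lambda(u_{k+1})\le\frac{8\lambda\|F_k\|^2}{\sigma^2}=\frac{8L\|F_k\|^3}{\sigma^2}\le\frac{\|F_k\|^2}8\le m^k_\lambda(u_k).$$
The first inequality gives the step bound in (4), so $u_{k+1}\in\mathcal B$. Lemma 1 then gives the residual bound in (4). Thus $(u_k)$ is a Cauchy sequence, and its limit has the stated properties. ∎

## 4 Isotropic processes in every dimension

In this section, "equivariant" refers to a fixed group, either the translations or all isometries. Equivariant objects are measurable functions of $\Pi$, defined on a fixed invariant event of probability one.

### 4.1 Assumptions

We start from an equivariant point set $X$. Condition (i) below says that its residual is small. Condition (ii) says that gradients can be approximately recovered from their values on $X$.

**Assumption 1.** There are deterministic constants $\rho,A,\varepsilon>0$ such that every unit ball contains at most $A\rho$ points of $X$, and the following hold.

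(i) There is an equivariant vector field $R$ with $|R|\le\varepsilon$ and
$$\frac1\rho\sum_{x\in X}f(x)-\int f=\int\langle R,\nabla f\rangle\qquad(f\in\mathcal S).$$

(ii) There are equivariant matrix kernels with $|K(z,x)|\le A\,\mathrm w(z-x)$ and $|E(z,y)|\le\varepsilon\,\mathrm w(z-y)$ such that
$$\nabla f(z)=\frac1\rho\sum_{x\in X}K(z,x)\nabla f(x)+\int E(z,y)\nabla f(y)\,dy\qquad(f\in\mathcal S).$$

### 4.2 Correction of a point process

**Proposition 1.** *There are $\varepsilon_0,C>0$, depending only on $d$ and $A$, with the following property. If Assumption 1 holds with $\varepsilon\le\varepsilon_0$, then there are equivariant vectors $(u_x)_{x\in X}$ with $|u_x|\le C\varepsilon$ such that the points $x+u_x$ satisfy (1).*

*Proof.* Let $\mathcal U$ be the Banach space of bounded equivariant families $(u_x)_{x\in X}$. Its norm is the supremum over all points and realizations.

Call two bounded equivariant vector fields *equivalent* if, in every realization, they have the same integral against every $\nabla f$ with $f\in\mathcal S$. Let $\|r\|$ be the infimum of the supremum norms of the fields equivalent to $r$. Dividing out the null space of this seminorm gives a normed space $\mathcal V$.

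Define
$$F(u)(z):=R(z)+\frac1\rho\sum_{x\in X}u_x\int_0^1\varphi(z-x-tu_x)\,dt .$$
Since $\varphi*\nabla f=\nabla f$, we have
$$\int\langle F(u),\nabla f\rangle=\frac1\rho\sum_{x\in X}f(x+u_x)-\int f .$$
So a zero of $F$ in $\mathcal V$ solves (1). We have $\|F(0)\|\le\varepsilon$. By the bound on the number of points in unit balls, the second derivative of $F$ is bounded on $\mathcal B$ in terms of $d$ and $A$.

It remains to check (3). Represent $r\neq0$ by a field bounded by $2\|r\|$, and set
$$v_x:=-\int K(z,x)^\top r(z)\,dz .$$
Then $\|v\|\le C\|r\|$. By (ii), the field $r+J(0)v$ is equivalent to $y\mapsto\int E(z,y)^\top r(z)\,dz$, whose norm is at most $C\varepsilon\|r\|$. Theorem 1 therefore applies when $\varepsilon$ is small. ∎

### 4.3 Existence

**Lemma 2.** *Let $d\ge2$. There are a constant $\rho_0$, a $1$-net $N_0$, a hard-core set $Y$, and signed measures $(\tau_i)_{i\in N_0}$, all isotropic Poisson factors, such that*
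$$\sum_{y\in Y}\delta_y-\rho_0\,dx=\sum_{i\in N_0}\tau_i .$$
*Each $\tau_i$ annihilates affine functions, has total variation at most $C$, and is supported within distance $C$ of $i$.*

*Proof.* We first build a locally finite system of paths to infinity. Take independent $2^k$-nets $N_k$ for $k\ge0$. Join each point of $N_k$ by a segment to its nearest point in $N_{k+1}$, which is almost surely unique.

The net $N_k$ has intensity at most $C2^{-kd}$, and its segments have length at most $2^{k+1}$. By stationarity, the expected number of them meeting a given unit ball is at most $C2^{-k(d-1)}$. This is summable, so every bounded set meets finitely many segments. Following the segments from $l\in N_0$ gives a path $\gamma_l$ to infinity. Each segment lies on finitely many of these paths.

Let $Q_i$ be the Voronoi cell of $i\in N_0$. It contains the ball of radius $1/2$ about $i$ and lies in the ball of radius $1$. Convolve its indicator with a smooth radial probability density supported in the ball of radius $1/2$, and call the result $\psi_i$. The $\psi_i$ form a partition of unity with $\psi_i(i)=1$. Define
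$$q_{ij}:=\sum_{l\in N_0}\rho_0\operatorname{vol}(Q_l)\int_{\gamma_l}(\psi_i\,d\psi_j-\psi_j\,d\psi_i).$$
This is a finite sum. It is antisymmetric in $i,j$ and vanishes for $|i-j|>3$. The integrands sum over $j$ to $-d\psi_i$, so $\sum_jq_{ij}=\rho_0\operatorname{vol}(Q_i)$.

Round $q_{ij}$ toward zero, and let $\bar q_{ij}\in(-1,1)$ be the remainder, which is again antisymmetric. The measures
$$\mu_i:=\rho_0\mathbf 1_{Q_i}\,dx-\sum_j\bar q_{ij}\,\delta_{(i+j)/2}$$
sum to $\rho_0\,dx$, and each has an integer mass $n_i$.

The centroid of $Q_i$ is at distance at least $c=c(d)$ from $\partial Q_i$. For large $\rho_0$, we have $n_i\ge2$, and the barycenter of $\mu_i$ is within $c/4$ of that centroid. Place $n_i$ equally spaced points on the segment of length $c/2$ that is centered at the barycenter and parallel to the first segment of $\gamma_i$. Let $Y$ consist of all these points. Let $\tau_i$ be the counting measure of the points in $Q_i$, minus $\mu_i$. ∎

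**Theorem 2.** *For every $d\ge2$ there is $\chi_d>0$ such that, for each $\chi\in(0,\chi_d]$, there is a hard-core stealthy point process with parameter $\chi$ that is an isotropic Poisson factor.*

*Proof.* Let $X:=\delta Y$ and $\rho:=\rho_0\delta^{-d}$. Then
$$\frac1\rho\sum_{x\in X}\delta_x-dx=\sum_{a\in\delta N_0}\tilde\tau_a .$$
Here $\tilde\tau_a$ annihilates affine functions, has total variation $O(\delta^d)$, and is supported within $O(\delta)$ of $a$.

By Taylor's formula and $\nabla f=\varphi*\nabla f$, Assumption 1(i) holds with
$$R(z):=\sum_a\int\!\!\int_0^1(1-t)\,\big\langle\nabla\varphi(a+t(y-a)-z),\,y-a\big\rangle\,(y-a)\,dt\,d\tilde\tau_a(y)=O(\delta^2).$$
Assumption 1(ii) holds with $K(z,x):=\varphi(z-x)I$ and
$$E(z,y):=-\sum_a\int\varphi(z-x)\varphi(x-y)\,d\tilde\tau_a(x)\;I=O(\delta^2)\,\mathrm w(z-y).$$
The constant $A$ is independent of $\delta$. For small $\delta$, Proposition 1 gives a stealthy isotropic factor. The points move by $O(\delta^2)$ and were $c\delta$-separated, so the result is hard-core. ∎

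## 5 Regular periodic solutions

Near the counting threshold almost every degree of freedom is needed, so we must control the rank of the linearization exactly.

Fix a period lattice $P$. A *Bloch field* of momentum $\theta\in\mathbb R^d$ is a vector field
$$W(x)=\sum_{\zeta\in\theta+P^*,\ |\zeta|\le1}w_\zeta\,e^{i\langle\zeta,x\rangle},$$
where $w_\zeta\in\mathbb C\zeta$ for $\zeta\ne0$, and $w_0\in\mathbb C^d$ is arbitrary. Its norm $\|W\|$ is the Euclidean norm of its coefficients. Every sequence of unit Bloch fields has a subsequence whose momenta (modulo $P^*$) and coefficients converge to those of a unit Bloch field.

A *regular solution* is a periodic set that satisfies (2) and on which no nonzero Bloch field vanishes.

### 5.1 Assumptions

Let $d\in\{2,3\}$. We write points as $(x',y)$ and frequencies as $(\xi,\omega)$, with $x',\xi\in\mathbb R^{d-1}$. Put $\mathcal D:=\{\xi:0<|\xi|\le1\}$. A *class* of a lattice $\Gamma\subset\mathbb R^{d-1}$ is the intersection of $\mathcal D$ with a coset of $\Gamma$.

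**Assumption 2.** We are given $\beta\in(4/3,2)$, $g>1$, $\eta>0$, lattices $\Gamma_1,\dots,\Gamma_T\subset\mathbb R^{d-1}$, and functions $\nu_1,\dots,\nu_T:\mathcal D\to[0,2]$ with the following properties.

(i) The $\Gamma_i$ have a common covolume $\Delta$ and together generate a lattice $\Gamma_*$. Nonzero vectors of each $\Gamma_i$ have length at least $g$.

(ii) The sum of $\nu_i$ over each class of $\Gamma_i$ is at most $d$. If $d=3$, then $\nu_i$ vanishes on every class that contains two parallel vectors.

(iii) For all $\xi\in\mathcal D$,
$$\frac\beta T\sum_{i=1}^T\nu_i(\xi)\ge2\sqrt{1-|\xi|^2}+\eta .$$

A layer with reciprocal lattice $\Gamma_i$ imposes $d$ conditions on each class, and $\nu_i$ shares them among the members of that class. Property (iii) says that every frequency receives enough conditions.

Let $m$ be a multiple of $T$, and extend the indices of $\Gamma_i$ and $\nu_i$ periodically to $\mathbb Z$. For $m$-periodic shifts $a_j\in\mathbb R^{d-1}$, set
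$$X_0:=\bigcup_{j\in\mathbb Z}(\Gamma_j^*+a_j)\times\{y_j\},\qquad y_j:=2\pi j/\beta .$$
This set is periodic with $P^*=\Gamma_*\times(\beta/m)\mathbb Z$, and it has
$$\chi=\frac{V_d}{2d\beta\Delta}. \tag{5}$$
Write $\mathrm M$ for the mean over $X_0$. Averaging within layers first, we find that for $\zeta=(\xi,\omega)$ with $|\xi|<g$,
$$\mathrm M\big[e^{i\langle\zeta,x\rangle}\big]=\begin{cases}1&\text{if }\zeta\in\{0\}\times\beta\mathbb Z,\\0&\text{otherwise.}\end{cases} \tag{6}$$
In particular, $X_0$ satisfies (2) for all shifts.

### 5.2 Generic shifts

**Lemma 3.** *Under Assumption 2, we can choose $m$ and $(a_j)$ so that every Bloch field vanishing on $X_0$ has the form $W(x',y)=(0,w(y))$.*

*Proof.* **Step 1: the equations.** Fix $\theta=(\theta',\theta_d)$, and let $\Xi:=(\theta'+\Gamma_*)\cap\mathcal D$. The part of $W$ with horizontal frequency $\xi\in\Xi$ is $\nabla(e^{i\langle\xi,x'\rangle}f_\xi(y))$. Up to an exponential factor, $f_\xi$ is a polynomial in $e^{i\beta y/m}$ of degree at most
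$$D(\xi):=2m\sqrt{1-|\xi|^2}/\beta .$$
So $f_\xi=0$ if it has more than $D(\xi)$ zeros among $y_1,\dots,y_m$, counted with multiplicity.

If $W$ vanishes on layer $j$, then for every class $Q\subseteq\Xi$ of $\Gamma_j$,
$$\sum_{\xi\in Q}e^{i\langle\xi,a_j\rangle}\big(i\xi f_\xi(y_j),\ f_\xi'(y_j)\big)=0. \tag{7}$$
The frequency $\xi=0$ does not enter these equations, because $g>1$.

We make the following claim for $m$ large, independently of $\theta$. If $I\subseteq\{1,\dots,m\}$ omits at most $d$ indices, then the equations (7) with $j\in I$ force every $f_\xi$ to vanish, unless $(a_j)_{j\in I}$ lies in a set with empty interior. The minors of this linear system are entire functions of the shifts. It therefore suffices to find one *complex* choice of shifts for which the system is injective.

**Step 2: a linear program.** Choose $v\in\mathbb R^{d-1}$ so that $\xi\mapsto\langle\xi,v\rangle$ is injective on $\Xi$. When $d=3$, discard the classes that contain two parallel vectors, and fix their variables below at zero. Maximize $\sum_{j,\xi}j\langle\xi,v\rangle\,n_{j,\xi}$ subject to
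$$0\le n_{j,\xi}\le2,\qquad\sum_{\xi\in Q}n_{j,\xi}\le d\ \ \text{for each class }Q\text{ of }\Gamma_j,\qquad\sum_{j=1}^mn_{j,\xi}=\sum_{j=1}^m\nu_j(\xi).$$
The choice $n_{j,\xi}=\nu_j(\xi)$ is feasible. Let $n$ be optimal, and let $p(\xi)$ be Lagrange multipliers for the equality constraints. On each class of each layer, $n$ then maximizes $\sum_\xi\ell_j(\xi)n_{j,\xi}$ under the inequality constraints alone, where
$$\ell_j(\xi):=p(\xi)+j\langle\xi,v\rangle .$$

Suppose that $\ell_j$ has no ties on $Q$. *Credit* $2$ to the member $\xi_1$ with the largest value. Credit $d-2$ to the member $\xi_2$ with the next largest value, if there is one, and $0$ to the others. A maximizer gives positive mass to a member only when all higher members have mass $2$. Hence the credit of $\xi$ is at least $n_{j,\xi}$.

Two distinct frequencies tie for at most one $j$, and classes have bounded size. So a given $\xi$ lies in a class with a tie for at most $CT$ layers. By Assumption 2(iii), its total credit from the layers in $I$ is at least
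$$D(\xi)+m\eta/\beta-2(CT+d).$$
This exceeds $D(\xi)$ for large $m$.

**Step 3: degeneration.** Set $a_j=-itjv$, substitute $f_\xi=e^{tp(\xi)}\tilde f_\xi$, and let $t\to+\infty$. The term of $\xi$ in (7) carries the factor $e^{t\ell_j(\xi)}$.

For a class without ties, divide (7) by $e^{t\ell_j(\xi_1)}$. The limiting equations are $\tilde f_{\xi_1}(y_j)=\tilde f_{\xi_1}'(y_j)=0$.

If $d=3$, also take the horizontal component of (7) orthogonal to $\xi_1$, and divide it by $e^{t\ell_j(\xi_2)}$. Since $\xi_2$ is not parallel to $\xi_1$, the limiting equation is $\tilde f_{\xi_2}(y_j)=0$.

In the limit, each $\tilde f_\xi$ has at least as many zeros as its credit. The limiting system is therefore injective, and so is the system for large $t$. This proves the claim.

**Step 4: all momenta at once.** Put $N:=m(d-1)$. Let $\Sigma$ be the set of pairs $(\theta,a)$ for which the full system (7) is not injective, with $\theta$ in a closed fundamental cell and $a\in[0,1]^N$. This set is definable in the o-minimal structure $\mathbb R_{\rm an}$. We use two facts about such sets [7]:

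- a set of dimension at least $k$ has a coordinate projection to $\mathbb R^k$ with nonempty interior;
- the dimension of a set is at most that of a projection of it, plus the largest dimension of a fiber.

Deleting $d$ coordinates of $a$ affects at most $d$ layers. By the claim and the first fact, the fiber of $\Sigma$ over each $\theta$ has dimension less than $N-d$. Thus $\dim\Sigma<N$, and some $a$ makes (7) injective for all $\theta$.

For this $a$, a Bloch field vanishing on $X_0$ has only the horizontal frequency $0$. Its horizontal component is then constant, hence zero. ∎

### 5.3 Removing the remaining kernel

The fields left by Lemma 3 arise because the layers are flat. We corrugate the layers with a wave of amplitude $s$. This creates singular values of order $s$ and a residual of order $s^3$, which Theorem 1 can remove.

**Proposition 2.** *Under Assumption 2, there is a regular solution with $\chi$ given by (5).*

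*Proof.* Take $X_0$ from Lemma 3. Choose $k=(\kappa,k_d)$ in the rational span of $P^*$ with
$$0<2|\kappa|<g-1,\qquad1-\beta/2<k_d<\beta-1 .$$
This is possible because $\beta>4/3$. Pass to a sublattice of $P$ so that $k\in P^*$. Lemma 3 remains valid: a Bloch field for the sublattice that vanishes on $X_0$ is a sum of Bloch fields for the original lattice, each vanishing on $X_0$.

Choose a unit vector $e\perp k$ whose last component $e_d$ is nonzero. For a vector $b\in\mathbb C^d$ to be determined, let
$$X_s:=\Big\{x+s\,e\cos\langle k,x\rangle+s^2\operatorname{Re}\big(b\exp(2i\langle k,x\rangle)\big):x\in X_0\Big\}.$$

**The residual.** Expand the mean of $\exp(-i\langle\zeta,\cdot\rangle)$ over $X_s$ in powers of $s$, for $0<|\zeta|\le1$, and use (6). The constant term vanishes.

The linear term can be nonzero only for $\zeta=\pm(k+(0,n\beta))$. Since $0<k_d<\beta-1$, this forces $n=0$. The term then vanishes because $\langle k,e\rangle=0$.

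The quadratic term can be nonzero only for $\zeta=\pm(2k+(0,n\beta))$. For the plus sign it equals
$$-\tfrac18\langle\zeta,e\rangle^2-\tfrac i2\,\zeta^\top b,$$
and the minus sign gives the complex conjugate. At most two vectors $2k+(0,n\beta)$ lie in the unit ball, and they are linearly independent. Choose $b$ to cancel these terms. The residual of (2) at $X_s$ is then $O(s^3)$.

**The linearization.** We claim that for all small $s>0$ and all Bloch fields $W$,
$$\max_{x\in X_s}|W(x)|\ge cs\|W\|. \tag{8}$$
Suppose not. Then there are $s_n\to0$ and unit Bloch fields $W_n\to W$ such that
$$W_n(x)+s_n\cos\langle k,x\rangle\,\partial_eW_n(x)=o(s_n)\qquad\text{on }X_0. \tag{9}$$
By Lemma 3, $W=(0,w(y))$ with $w=\sum_\omega w_\omega\exp(i\omega y)\ne0$ and $w(y_j)=0$ for all $j$. Hence there is a pair $\omega,\ \omega-\beta\in[-1,1]$ with $w_\omega=-w_{\omega-\beta}\ne0$. Conjugating the $W_n$ if necessary, we may assume $\beta-1\le\omega\le\beta/2$.

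Put $\zeta:=(0,\omega)-k$. Its last component lies in $(0,\beta-1)$. Choose $\zeta_n\to\zeta$ in the frequency coset of $W_n$. By (6), the mean $\mathrm M[W_n\exp(-i\langle\zeta_n,x\rangle)]$ is just the coefficient of $W_n$ at $\zeta_n$, which is parallel to $\zeta_n$.

Multiply (9) by $\exp(-i\langle\zeta_n,x\rangle)$, take the mean, project orthogonally to $\zeta_n$, and divide by $s_n$. In the limit we find that
$$\mathrm M\big[\cos\langle k,x\rangle\,\partial_eW\,\exp(-i\langle\zeta,x\rangle)\big]=\Big(0,\ \tfrac{i}{2}e_d\big(\omega w_\omega+(\omega-\beta)w_{\omega-\beta}\big)\Big)=\big(0,\ \tfrac i2e_d\beta w_\omega\big)$$
is parallel to $\zeta$. But this vector is nonzero and vertical, while $\zeta$ has horizontal part $-\kappa\ne0$. This contradiction proves (8).

**The correction.** Regard the left side of (2) as a map of the periodic displacements of $X_s$. Its target is the real vector space of families $(F_\zeta)$ with $F_{-\zeta}=\overline{F_\zeta}$. The adjoint of its Jacobian evaluates the gradient of a trigonometric polynomial on $X_s$. So (8) with $\theta=0$ gives (3) with $\sigma=cs$, and $L$ is independent of $s$.

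For small $s$, Theorem 1 yields a solution of (2) within $O(s^2)$ of $X_s$. Moving the points by $O(s^2)$ changes the left side of (8) by $O(s^2)\|W\|$. This solution is therefore regular. ∎

### 5.4 Reaching the threshold

The next lemma shows that rotated triangular layers can share their conditions without waste. Put
$$S(r):=c_0\sqrt{1-r^2},\qquad c_0:=\frac{9\sqrt3}{4\pi}=1.2404\ldots$$

**Lemma 4.** *Let $\Gamma\subset\mathbb R^2$ be the triangular lattice with minimal distance $1$. There is a measurable $\nu:\mathbb R^2\to[0,2]$ that vanishes outside the unit disc and has the following properties. Almost everywhere, $\sum_{k\in\Gamma}\nu(\xi-k)=3$. For almost every $r\in(0,1)$, the mean of $\nu$ over the circle of radius $r$ is $S(r)$.*

See Appendix A.2 for the proof.

**Theorem 3.** *Let $\chi_2^*:=\pi/(4\sqrt3)$ and $\chi_3^*:=1/2$. For $d\in\{2,3\}$, there are regular solutions with $\chi$ arbitrarily close to $\chi_d^*$.*

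*Proof.* By Proposition 2, it suffices to verify Assumption 2.

Let $d=2$. Take $g>1$, $\beta\in(\sqrt3,2)$, $T=1$ and $\Gamma_1=g\mathbb Z$. A class has at most two members. By concavity, the sum of $2\sqrt{1-\xi^2}$ over a class is at most $2\sqrt3$. Hence $\nu_1:=(2\sqrt{1-\xi^2}+\eta)/\beta$ works with $\eta=\beta-\sqrt3$. Formula (5) gives $\chi=\pi/(4\beta g)$. Let $g\downarrow1$ and $\beta\downarrow\sqrt3$.

Let $d=3$. Take $g>1$ and $\beta\in(2/c_0,2)$, noting that $2/c_0>4/3$. Then $\beta S(r/g)>2\sqrt{1-r^2}$ on all of $[0,1]$. Convolve $\nu(\cdot/g)$ with a narrow smooth radial probability density. This gives a continuous $\tilde\nu$ with values in $[0,2]$ and sum $3$ over every coset of $g\Gamma$. For some $\eta>0$, its circular means are at least $(2\sqrt{1-r^2}+2\eta)/\beta$ for $r\le1$.

Multiplication by $z/\bar z$, for a nonzero Eisenstein integer $z$, rotates $\Gamma$ to a commensurate lattice, and these rotations are dense. Choose such a rotation $O_i$ with angle in $[2\pi(i-1)/T,\,2\pi i/T)$. Put $\Gamma_i:=gO_i\Gamma$. Let $\nu_i$ be zero on the classes containing two parallel vectors, and $\nu_i(\xi):=\tilde\nu(O_i^{-1}\xi)$ elsewhere.

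If the class of $\xi$ contains two parallel vectors, then $O_i^{-1}\xi$ lies on a line through two points of $g\Gamma$ of norm at most $2$. There are finitely many such lines, and each meets a circle at most twice. So each $\xi\in\mathcal D$ is affected for only boundedly many $i$. Uniform convergence of Riemann sums now gives Assumption 2(iii) for large $T$.

Since $\Delta=\sqrt3g^2/2$, formula (5) gives $\chi=1/(c_0\beta g^2)$. Let $g\downarrow1$ and $\beta\downarrow2/c_0$. ∎

## 6 Disorder up to the threshold

### 6.1 Preliminary lemmas

**Lemma 5.** *Let $Z$ be a regular solution with period lattice $P$ and density $\rho$. There is a real matrix kernel $K_0$, invariant under simultaneous translation of its arguments by $P$, such that $|K_0(z,x)|\le C_q(1+|z-x|)^{-q}$ for every $q$ and*
$$\nabla f(z)=\frac1\rho\sum_{x\in Z}K_0(z,x)\nabla f(x)\qquad(f\in\mathcal S).$$

See Appendix A.3 for the proof. The next lemma removes the long-range order of a crystal with arbitrarily small strain.

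**Lemma 6.** *Let $d\ge2$, let $P$ be a lattice, and let $\delta\in(0,1/2)$. There is a random volume-preserving diffeomorphism $\Theta$ of $\mathbb R^d$ with $|D\Theta-I|\le\delta$ such that the field $(\Theta(y)\bmod P)_{y\in\mathbb R^d}$ is a Poisson factor.*

*Proof.* Fix a large $r_1$, and put $r_{k+1}:=r_k^2$. Take independent $3r_k$-nets. The *balls of level $k$* have radius $r_k$ and are centered on the $k$-th net. The *shell* of such a ball is its outer layer of width $r_k^{3/4}$, and the rest is its *core*.

*Retain* a ball if it meets no shell of a higher level. Any two retained balls are then disjoint, or one lies in the core of the other.

The events that the origin is within $r_k/2$ of a center of level $k$ are independent, and each has probability at least $c$. The probability that the ball of radius $2r_k$ about the origin meets a shell of higher level is at most $C\sum_{l>k}r_l^{-1/4}$. This is summable in $k$. By the two Borel–Cantelli lemmas, every bounded set almost surely lies in infinitely many retained balls.

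Let $B$ be a retained ball of level $k$ with center $c_B$. Let $B'$ be the smallest retained ball strictly containing it. Let $b$ be the representative of $c_{B'}-c_B$ in a fixed fundamental cell of $P$. Choose a radial cutoff $\psi$ about $c_B$ that falls from $1$ to $0$ across the middle third of the shell, with $|D^j\psi|\le Cr_k^{-3j/4}$ for $j=1,2$. The vector field
$$v(y):=\psi\,b+\frac{\langle\nabla\psi,\,y-c_B\rangle\,b-\langle\nabla\psi,\,b\rangle\,(y-c_B)}{d-1}$$
is divergence-free and satisfies $|Dv|\le Cr_k^{-1/2}$.

Its time-one flow $\Psi_B$ preserves volume and is the identity near $\partial B$. For large $r_1$, it is the translation by $b$ near the core, and $|D\Psi_B-I|\le\delta$.

For $y\in\mathbb R^d$, let $B$ be the smallest retained ball containing $y$, and set
$$\Theta(y):=\Psi_B(y)-c_{B'}\pmod P .$$
On both sides of $\partial B$ this equals $y-c_{B'}$ modulo $P$. So it defines a smooth equivariant map to $\mathbb R^d/P$. Any lift to $\mathbb R^d$ has Jacobian determinant $1$ and derivative within $\delta$ of $I$. It is therefore a volume-preserving diffeomorphism. ∎

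### 6.2 Main result

**Theorem 4.** *Let $d=3$ and $0<\chi<1/2$, or let $d=2$ and $0<\chi<\pi/(4\sqrt3)$. There is a hard-core stealthy point process in $\mathbb R^d$ with parameter $\chi$ that is a Poisson factor. In particular, it is mixing of all orders.*

*Proof.* By Theorem 3 and scaling, it suffices to construct such a process with the density $\rho$ of a given regular solution $Z$. Take $\Theta$ from Lemma 6 and put $X:=\Theta^{-1}(Z)$. This is a Poisson factor, and it is hard-core uniformly in $\delta$. We verify Assumption 1 with $A$ fixed and $\varepsilon=O(\delta)$, using
$$\big|(\Theta x-\Theta z)-(x-z)\big|\le\delta|x-z|. \tag{10}$$

For (i), let $U$ be the mean-zero periodic solution of the Poisson equation $-\operatorname{div}\nabla U=\sum_{x\in Z}\delta_x-\rho$. Put $G:=\nabla U$, which is locally integrable. By (2), the Fourier coefficients of $G$ vanish on a ball of radius larger than $1$. So there is a real radial Schwartz function $\varphi_1$, with Fourier transform equal to $1$ on the unit ball, such that $\varphi_1*G=0$.

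Test the Poisson equation against $f\circ\Theta^{-1}$, and use that $\Theta$ preserves volume. This gives the identity in (i) with
$$R(z):=\frac1\rho\int\varphi_1(z-\Theta^{-1}x)\,D(\Theta^{-1})(x)\,G(x)\,dx .$$
By (10), $R(z)$ differs by $O(\delta)$ from $\rho^{-1}(\varphi_1*G)(\Theta z)=0$.

For (ii), apply Lemma 5 to $f(\cdot+z-\Theta z)$ at the point $\Theta z$. With $K(z,x):=K_0(\Theta z,\Theta x)$, we obtain
$$\nabla f(z)=\frac1\rho\sum_{x\in X}K(z,x)\nabla f(z+\Theta x-\Theta z).$$
Hence the identity in (ii) holds with
$$E(z,y):=\frac1\rho\sum_{x\in X}K(z,x)\big[\varphi(z+\Theta x-\Theta z-y)-\varphi(x-y)\big].$$
By (10) and the rapid decay of $K_0$ and $\varphi$, we have $|E(z,y)|\le C\delta\,\mathrm w(z-y)$.

None of $R$, $K$, $E$ depends on the lift of $\Theta$, so all three are equivariant. For small $\delta$, Proposition 1 gives a stealthy Poisson factor. The points move by $O(\delta)$, so it is hard-core. ∎

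## 7 Conclusion and future work

We constructed mixing stealthy point processes in every dimension $d\ge2$. In three dimensions they exist throughout the range $\chi<1/2$ predicted by counting equations. One LM theorem, based on the majorization lemma, corrected both the periodic and the random configurations.

Several questions remain open. The planar range $\pi/(4\sqrt3)\le\chi<1/2$ is not covered, nor is the full range for $d\ge4$. By Section 6, both would follow from the existence of regular periodic solutions there. We do not know whether isotropy and mixing can hold together near the threshold, or whether mixing is impossible for $\chi>1/2$.

## Appendix A Deferred proofs

### A.1 Proof of Lemma 1

Write $a:=\|F_k\|$, $b:=\|F_k+J_k(u-u_k)\|$ and $h:=\|u-u_k\|$. The hypothesis gives
$$Lah^2\le a^2-b^2\le2a(a-b),$$
so $b+Lh^2/2\le a$. Since $J$ is $L$-Lipschitz,
$$\|F(u)\|^2\le\Big(b+\frac L2h^2\Big)^2=b^2+Lh^2\Big(b+\frac L4h^2\Big)\le b^2+Lah^2\le2m^k_\lambda(u).\qquad∎$$

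### A.2 Proof of Lemma 4

Each point $p\in\mathbb R^2$ will distribute three units among the points of $\Gamma$ within distance $1$, by a translation-invariant rule. We define $\nu(p-k)$ to be the *share* given to $k$. The *mean at radius $r$* is the mean share of $0$ as $p$ runs over the circle $|p|=r$. Null sets are ignored.

Call $k$ *near*, *middle* or *far* according as $|p-k|$ lies in $(0,\frac12)$, $(\frac12,\frac{\sqrt3}2)$ or $(\frac{\sqrt3}2,1)$. We use the following elementary facts.

- The three vertices of the lattice triangle containing $p$ are within distance $1$ of $p$.
- At most one other lattice point is within distance $1$. It is far, and among the three vertices it is adjacent only to the two nearest.
- At most one vertex is near. If none is, we call $p$ *central*. Then $p$ lies in the medial triangle, and all three vertices are middle.

**Step 1: initial shares.** A central point gives $1$ to each vertex. Otherwise the near vertex, at distance $r$, receives $S(r)$. The other two vertices each receive $(3-S(r))/2\in[0.879,0.963]$. The means at near radii are now correct, and near shares will not change.

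**Step 2: removing excess at far radii.** Let $r$ be a far radius, and put $v:=1-r^2\in(0,\frac14)$. The fraction of the circle on which $0$ is a vertex is
$$\phi(v)=1-\frac6\pi\arccos\frac{\sqrt3}{2r},\qquad\phi'(v)=\frac{3\sqrt3}{\pi(1-v)\sqrt{1-4v}} .$$
Thus $\phi$ is convex and $1.65v\le\phi\le4v$. The current mean falls short of $S(r)$ by at most
$$c_0\sqrt v-1.45v\le c_0^2/5.8<0.266 .$$

Suppose that $p$ has two far vertices, and that its near vertex is at distance $r_1$. Then $1+r_1^2-\sqrt3r_1>3/4$, so $r_1<0.159$. Such points occupy a fraction at most $\frac6\pi\arcsin0.159<0.31$ of the circle. Their contribution to the mean is at most
$$0.963\min\{4v,\,0.31\}\le0.963\sqrt{1.24v}<S(r).$$
At every other point where $0$ is a far vertex, there is a middle vertex. If the mean exceeds $S(r)$, pass a common fraction of the far share to this middle vertex until equality holds. After this, the mean at each far radius is $S(r)-e$, with $0\le e=e(r^2)\le0.266$.

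Middle shares now lie in $[0.879,1]$, except that they may reach $1.926$ when $p$ has a far vertex. Let $r$ be a middle radius, and let $\gamma\in[0^\circ,30^\circ]$ be the angle from $p$ to the nearest edge direction. A far vertex requires
$$\cos(60^\circ-\gamma)<\frac{r^2+1/4}{2r}\le\frac1{\sqrt3},$$
so $\gamma<5.27^\circ$. This is a fraction less than $0.176$ of the circle. The mean $\bar\nu$ at a middle radius therefore lies in $[0.879,1.163]$.

**Step 3: exchanges.** Let $k,k'$ be adjacent lattice points within distance $1$ of $p$, neither of them near. Put $u:=|p-k|^2$ and $u':=|p-k'|^2$. Let $h$ be the distance from $p$ to the line $kk'$. Transfer $\frac\pi3h\,t(u,u')$ from $k'$ to $k$, where $t$ is antisymmetric.

Along a circle about $k$, we have $|du'|=2h\,|d\gamma|$. Each of the six neighbors of $k$ attains every value $u'\in(\frac14,1)$ twice. So the mean at squared radius $u$ changes by
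$$\int_{1/4}^1t(u,u')\,du'. \tag{11}$$

On the middle range $u\in[\frac14,\frac34]$, the function $c_0\sqrt{1-u}$ exceeds its chord by an amount $b(u)\in[0,0.031]$. The chord has slope $-a$, where $a:=c_0(\sqrt3-1)=0.908\ldots$ The function $q:=b-\bar\nu$ has oscillation at most $0.315$. Define
$$t(u,u'):=\begin{cases}2e(u)&u\text{ far},\ u'\text{ middle},\\[2pt]\frac a2\operatorname{sgn}(u'-u)+2\big(q(u)-q(u')\big)&u,u'\text{ middle},\\[2pt]0&u,u'\text{ far},\end{cases}$$
and extend it by antisymmetry.

By (11), the means at far radii become $S$. The means at middle radii become $S$ plus a constant. This constant is zero, because
$$\int\nu=3\cdot\frac{\sqrt3}2=\frac{2\pi c_0}3=\int_{|\xi|\le1}S(|\xi|)\,d\xi .$$

**Step 4: the shares lie in $[0,2]$.** A transfer from a middle point to a far point lies in $[0,\,0.56h]$. Here $h\le\sqrt{39}/8$, so the transfer is at most $0.438$.

A transfer from the farther of two middle points to the nearer lies in $[-0.19h,\,1.14h]$. Here $h\le1/\sqrt2$, and $h\le\sqrt3/4$ if $p$ is central.

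The cases are as follows.

- A far point starts in $[0,0.963]$, loses nothing, and gains at most $0.876$.
- If there is exactly one middle vertex, it starts in $[0.879,1.926]$, gains nothing, and loses at most $0.876$.
- If there are exactly two, both start in $[0.879,0.963]$ and gain at most $0.807$. The farther one loses at most $0.807$. The nearer one loses at most $0.135+0.438$.
- If $p$ is central, each vertex starts at $1$ and gains at most $2\cdot1.14\cdot\sqrt3/4<0.99$. The farthest vertex loses at most the same amount. The other two are within $\sqrt7/4$ of $p$, so each loses at most $(1.14+0.19)\sqrt3/4+0.56\sqrt7/4<0.95$. ∎

### A.3 Proof of Lemma 5

For $f\in\mathcal S$, Poisson summation shows that
$$W_\theta(z):=\sum_{p\in P}\nabla f(z+p)\,e^{-i\langle\theta,p\rangle}$$
is a Bloch field of momentum $\theta$. Its mean over $\theta\in\mathbb R^d/P^*$ is $\nabla f(z)$.

Fix $\theta_0$. For $\theta$ near $\theta_0$, the frequencies of $W_\theta$ are among the $\theta+k$ with $k\in P^*$ and $|\theta_0+k|\le1$. If $\theta_0+k\ne0$, write the coefficient at $\theta+k$ as a scalar multiple of $\theta+k$. Otherwise treat it as a free vector.

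Let $x_1,\dots,x_n$ represent $Z$ modulo $P$. The linear map from these parameters to the values at $x_1,\dots,x_n$ is smooth in $\theta$. By regularity it is injective at $\theta_0$, so it has a smooth left inverse nearby. A partition of unity on $\mathbb R^d/P^*$ then gives
$$W_\theta(z)=\sum_{l=1}^nA_l(\theta,z)\,W_\theta(x_l).$$
The matrices $A_l$ do not depend on $f$. They are smooth in $\theta$, uniformly for $z$ in a fundamental cell.

Taking the mean over $\theta$ expresses $\nabla f(z)$ in terms of the values $\nabla f(x_l+p)$. The coefficients are Fourier coefficients of $A_l(\cdot,z)$, so they decay rapidly in $p$. Take their real parts, multiply by $\rho$, and extend to all $z$ by periodicity. ∎

## References

1. M. Aizenman, S. Goldstein, J. L. Lebowitz. Bounded fluctuations and translation symmetry breaking in one-dimensional particle systems. *J. Stat. Phys.* 103 (2001).
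2. L. Alon, M. Kummer, P. Kurasov, C. Vinzant. Higher dimensional Fourier quasicrystals from Lee–Yang varieties. *Invent. Math.* 239 (2025).
3. R. D. Batten, F. H. Stillinger, S. Torquato. Classical disordered ground states: super-ideal gases and stealth and equi-luminous materials. *J. Appl. Phys.* 104 (2008).
4. A. Bondarenko, D. Radchenko, M. Viazovska. Optimal asymptotic bounds for spherical designs. *Ann. of Math.* 178 (2013).
5. X. Chen, R. S. Womersley. Existence of solutions to systems of underdetermined equations and spherical designs. *SIAM J. Numer. Anal.* 44 (2006).
6. J. Draisma. A tropical approach to secant dimensions. *J. Pure Appl. Algebra* 212 (2008).
7. L. van den Dries. *Tame Topology and O-minimal Structures*, Chapter 4. Cambridge University Press, 1998. For $\mathbb R_{\rm an}$: A generalization of the Tarski–Seidenberg theorem, and some nondefinability results. *Bull. Amer. Math. Soc.* 15 (1986).
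8. A. Gabrielli, M. Joyce, S. Torquato. Tilings of space and superhomogeneous point processes. *Phys. Rev. E* 77 (2008).
9. S. Gao, S. Jackson, E. Krohne, B. Seward. Forcing constructions and countable Borel equivalence relations. *J. Symb. Log.* 87 (2022).
10. S. Ghosh, J. L. Lebowitz. Generalized stealthy hyperuniform processes: maximal rigidity and the bounded holes conjecture. *Comm. Math. Phys.* 363 (2018).
11. L. M. Graves. Some mapping theorems. *Duke Math. J.* 17 (1950).
12. K. Levenberg. A method for the solution of certain non-linear problems in least squares. *Quart. Appl. Math.* 2 (1944); D. W. Marquardt. An algorithm for least-squares estimation of nonlinear parameters. *J. SIAM* 11 (1963).
13. P. Kurasov, P. Sarnak. Stable polynomials and crystalline measures. *J. Math. Phys.* 61 (2020).
14. R. Lachièze-Rey. Hyperuniform random measures, transport and rigidity. Preprint, 2025.
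15. A. S. Marks, S. T. Unger. Borel circle squaring. *Ann. of Math.* 186 (2017).
16. N. Marumo, T. Okuno, A. Takeda. Majorization-minimization-based Levenberg–Marquardt method for constrained nonlinear least squares. arXiv:2004.08259.
17. D. J. Rudolph. Rectangular tilings of $\mathbb R^n$ and free $\mathbb R^n$-actions. In *Dynamical Systems*, Lecture Notes in Math. 1342, Springer, 1988.
18. A. Sütő. Crystalline ground states for classical particles. *Phys. Rev. Lett.* 95 (2005).
19. S. Torquato, G. Zhang, F. H. Stillinger. Ensemble theory for stealthy hyperuniform disordered ground states. *Phys. Rev. X* 5 (2015).
20. O. U. Uche, F. H. Stillinger, S. Torquato. Constraints on collective density variables: two dimensions. *Phys. Rev. E* 70 (2004).
21. G. Zhang, F. H. Stillinger, S. Torquato. Ground states of stealthy hyperuniform potentials. II. Stacked-slider phases. *Phys. Rev. E* 92 (2015).
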